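\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\kb}{\overline{k}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\td}{\tilde{\partial}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pf}{pf}

\begin{document}

\title[Invariant fields of spin representations]{The invariant fields of spin representations in characteristic $2$}
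\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Noether's problem for the spinor group $\Spin_n$ asks whether the field of invariants of a generically free representation is purely transcendental. We give a positive answer for the spin representation, for every $n\geq 33$ and over every field of characteristic $2$. No auxiliary variables are adjoined. The proof attaches a Lagrangian subspace to a spinor and linearizes the action of its stabilizer by a logarithmic derivative. It follows that, for odd $n\geq 33$, the group $\Spin_n$ has a versal torsor over a rational function field whose transcendence degree is the essential dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, $G$ a linear algebraic group over $k$, and $W$ a generically free representation of $G$. \emph{Noether's problem} asks whether the field $k(W)^G$ is \emph{rational}, that is, purely transcendental over $k$. The weaker questions of stable and retract rationality depend only on $G$. Among connected groups, the most studied open cases are $\PGL_n$ and the split spinor groups $\Spin_n$; see \cite{CTS,RS}. The basic faithful representation of $\Spin_n$ is the \emph{spin representation}, of dimension $2^{\lfloor n/2\rfloor}$. For even $n$, it is the sum of the two half-spin representations.

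We recall what is known about $\Spin_n$. Bogomolov \cite{Bo} stated that the invariant fields of simply connected simple complex groups are stably rational, but his argument breaks down for spinor groups; see \cite[Section~1]{RS}. Kordonski\u{\i} \cite{Ko} proved stable rationality over $\mathbb C$ for $n=7,10$. In characteristic different from $2$ and for $n\leq14$, Merkurjev \cite{Me} proved retract rationality, and Reichstein--Scavia \cite{RS} proved stable rationality. Merkurjev conjectured that retract rationality fails for $n\geq15$ in these characteristics.

These results depend on the classification of spinors and quadratic forms of small dimension, as in \cite{Ig}, where generic stabilizers are large. For $n\geq15$, the spin representation is generically free \cite{GG}, and the essential dimension of $\Spin_n$ grows exponentially in every characteristic \cite{BRV,To}. Thus the method does not extend. To our knowledge, the rationality of the invariant field of the spin representation has not been established for any $n\geq17$, over any field. We establish it in characteristic $2$ for all large $n$.

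\begin{theorem}[see Theorem~\ref{main}]\label{MT1}
Let $k$ be a field of characteristic $2$, and let $n\geq33$. The field of invariants of $\Spin_n$ on its spin representation is rational over $k$.
\end{theorem}

We now describe the proof. Let $n=2m+1$, and let $V$ and $S$ be the vector and spin representations. In characteristic $2$, the polar form $B$ of $V$ is alternating, and orthogonal vectors commute in the Clifford algebra. A subspace of $V$ of dimension $m+1$ on which $B$ vanishes will be called a \emph{Lagrangian}. The standard Lagrangian generates a commutative algebra
\[
L=k[x_1,\dots,x_m]/(x_1^2,\dots,x_m^2),
\]
and $S$ is a free $L$-module of rank one. The stabilizer of this Lagrangian in $\SO(V)$ is a non-reduced group scheme $U_0\rtimes A$, where $A=\alpha_2^m\rtimes\GL_m$. The logarithmic derivative identifies $\PP(S)/U_0$ birationally with a linear representation of $A$ (Proposition~\ref{log}).

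This describes pairs consisting of a spinor and a Lagrangian. The main difficulty is to remove the $m(m+1)/2$ parameters of the Lagrangian. We do so by constructing a Lagrangian from the spinor itself. The construction is chosen so that its equations are affine-linear in a large set of the logarithmic coordinates. It gives the following result, in which $\mathcal Q\subset\PP(S)$ denotes the invariant quadric.

\begin{theorem}[see Theorems~\ref{quadric} and~\ref{odd}]\label{MT2}
Let $k$ be a field of characteristic $2$, and let $m\geq16$.
\begin{enumerate}
\item[{\rm (1)}] The field $k(\mathcal Q)^{\Spin_{2m+1}}$ is rational.
\item[{\rm (2)}] If $m$ is odd, the field $k(\PP(S))^{\Spin_{2m+1}}$ is rational.
\end{enumerate}
\end{theorem}

Comparing $\Spin_{2m+1}$ with $\Spin_{2m+2}$, we deduce Theorem~\ref{MT1} from (1) when $n\equiv1,2\pmod4$, and from (2) when $n\equiv0,3\pmod4$. The next consequence uses rationality itself, and would not follow from stable rationality.

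\begin{corollary}[see Corollary~\ref{versal}]
Let $k$ be a field of characteristic $2$, and let $n\geq33$ be odd. There is a versal $\Spin_n$-torsor over $k(t_1,\dots,t_d)$, where $d$ is the essential dimension of $\Spin_n$.
\end{corollary}

\begin{remark}
Our results leave open Merkurjev's conjecture, which concerns characteristic different from $2$. They also leave open the rationality of the invariant field of a single half-spin representation. The bound $33$ comes from rough dimension counts, and we have not tried to optimize it.
\end{remark}

Several of our tools are classical. Slices and the no-name lemma are the usual means of proving rationality of quotients \cite{BK,CTS}. Writing spinors as exponentials goes back to Chevalley \cite{Ch}, and the use of logarithmic derivatives in positive characteristic to Jacobson and Cartier. The canonical isotropic subspace of a pencil of alternating forms in odd dimension comes from Kronecker's theory of pencils. Bhosle \cite{Bh} and Dolgachev--Duncan \cite{DD} used it to study intersections of two quadrics in characteristic $2$. In the negative direction, Erol--Valloni \cite{EV} recently found infinitesimal group schemes for which Noether's problem fails in characteristic $p\geq5$.

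\subsubsection*{The organization of this paper}
Section~\ref{Review} collects facts on invariant fields and spinor groups. Section~\ref{Geometry} treats the stabilizer of a Lagrangian. Section~\ref{Covariants} introduces the quadratic covariants from which Lagrangians will be built. Theorems~\ref{MT1} and~\ref{MT2} are proved in Section~\ref{Proof}, and Section~\ref{Applications} contains the applications.

\subsubsection*{Notation}
From now on, $k$ has characteristic $2$, $\kb$ is an algebraic closure of $k$, and $m\geq16$ is an integer. The letter $R$ denotes a commutative $k$-algebra, and a subscript $R$ denotes base change. A \emph{variety} is a geometrically integral separated $k$-scheme of finite type. Group schemes are affine and of finite type, but may be non-reduced. Stabilizers, fibers and invariants are scheme-theoretic. An action is \emph{generically free} if the stabilizers are trivial on a dense open subset. We write $\PP(W)$ for the space of lines in $W$.

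\section{Review of invariant fields and spinor groups}\label{Review}

\subsection{Invariant fields}
The following three lemmas are standard; cf.\ \cite{CTS,Mi}. We indicate the proofs, since we use non-reduced groups. An \emph{affine bundle} means a torsor under a vector bundle.

\begin{lemma}\label{noname}
Let a group scheme $H$ act generically freely on a variety $Y$. Let $Y'\to Y$ be an equivariant affine bundle, or the projective bundle of an equivariant vector bundle. Then $k(Y')^H$ is purely transcendental over $k(Y)^H$ of degree $\dim Y'-\dim Y$.
\end{lemma}

\begin{proof}
After shrinking $Y$, there is an $H$-torsor $Y\to Y/H$ over a variety \cite[Expos\'e~V, Th\'eor\`eme~8.1]{SGA3}. The bundle descends to $Y/H$, and it is trivial over the generic point.
\end{proof}

\begin{lemma}\label{slice}
Let $H$ be a smooth connected group, $P\subset H$ a closed subgroup scheme, and $\kappa\colon Y\to H/P$ an equivariant morphism from a variety. Let $Y_0$ be a nonempty $P$-stable open subscheme of $\kappa^{-1}(1)$. If $Y_0$ is a variety, then $k(Y)^H\simeq k(Y_0)^P$.
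\end{lemma}

\begin{proof}
The action map $H\times\kappa^{-1}(1)\to Y$ is a base change of $H\to H/P$. Hence $H\times Y_0$ is a $P$-torsor over a dense open subset of $Y$. Both fields are equal to $k(H\times Y_0)^{H\times P}$.
\end{proof}

\begin{lemma}\label{cone}
Let a smooth group $H$ act on a variety $Y$, and let $Y'\to Y$ be an equivariant line bundle. Then $k(Y')^H$ equals $k(Y)^H$ or $k(Y)^H(t)$, where $t$ is a homogeneous invariant of least positive degree.
\end{lemma}

\begin{proof}
The field $k(Y')^H$ is stable under the scaling action of $\mathbb G_m$, so it is generated by homogeneous elements. Their degrees form a subgroup of $\mathbb Z$.
\end{proof}

\subsection{The group $\Spin_{2m+1}$}
Let $L\coloneqq k[x_1,\dots,x_m]/(x_1^2,\dots,x_m^2)$. It has the basis $x^I=\prod_{i\in I}x_i$, where $I\subset\{1,\dots,m\}$. Let $L_j$ be its part of degree $j$, and put $L_{\leq j}\coloneqq L_0\oplus\dots\oplus L_j$. We have $L_j=\bigwedge^jL_1$. The partial derivatives $\partial_i$ are derivations of $L$.

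We write $S$ for the vector space $L$, and embed $L$ in $\End(S)$ by multiplication. The derivative of $a\in L$ is written $\partial_i(a)$, to distinguish it from a product of operators. Put
\[
V_0\coloneqq\langle x_1,\dots,x_m,\partial_1,\dots,\partial_m\rangle,\qquad
V\coloneqq k\cdot1\oplus V_0\subset\End(S).
\]
Then $q(y)\coloneqq y^2\in k$ is the split quadratic form of dimension $2m+1$. Its polar form $B(y,y')=yy'+y'y$ is alternating, with radical $k\cdot1$.

The algebra $\End(S)$ is the quotient of the Clifford algebra of $V$ which identifies the vector $1\in V$ with the unit. It is isomorphic to the even Clifford algebra. Thus $S$ is the spin representation of $G\coloneqq\Spin(V)$, which is absolutely irreducible. The group $\SO(V)=G/\mu_2$ consists of the isometries fixing $1$; see \cite[Section~23]{KMRT}. Therefore
\[
\SO(V)=\{g\in\PGL(S)\mid gVg^{-1}=V\}.
\]

For $a\in L$, let $\int a$ denote the coefficient of $x_1\cdots x_m$. The pairing $\langle s,s'\rangle\coloneqq\int ss'$ on $S$ is symmetric and nondegenerate. Let $\gamma^*$ be the adjoint of $\gamma\in\End(S)$. All elements of $V$ and of $L$ are self-adjoint. Hence $g^*g$ is a scalar whenever $g\in\GL(S_R)$ normalizes $V_R$. This scalar is $1$ for $g\in G(R)$.

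\subsection{The group $\Spin_{2m+2}$}\label{even}
Let $L'$ be the algebra defined like $L$ with the variables $x_0,\dots,x_m$. Let $V'$ be the span of all $x_i$ and $\partial_i$ with $0\leq i\leq m$, and put $G'\coloneqq\Spin(V')$. The half-spin representations $S^+$ and $S^-$ are the even and odd parts of $L'$.

For $e\coloneqq x_0+\partial_0$, we have $e^\perp\simeq V$. This gives $G\subset G'$, and both $S^+$ and $S^-$ restrict to $S$. The anisotropic lines form an open orbit in $\PP(V')$, isomorphic to $G'/GZ$, where $Z$ is the center of $G'$; see \cite[Section~3]{To}. If $m$ is even, then $Z\simeq\mu_4$ acts faithfully on $S^+$ by scalars. If $m$ is odd, then $Z\simeq\mu_2^2$ acts on $V'$, $S^+$ and $S^-$ by its three nontrivial characters.

\begin{theorem}[{Garibaldi--Guralnick \cite[Theorem~1.1]{GG}}]\label{free}
For odd $n\geq15$, the group $\Spin_n$ acts generically freely on the spin representation. For even $n\geq18$, the image of $\Spin_n$ in $\GL(S^+)$ acts generically freely on $S^+$.
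\end{theorem}

\section{Geometry of the stabilizer of a Lagrangian}\label{Geometry}

A \emph{Lagrangian} of $V_R$ is the inverse image of a Lagrangian direct summand of the symplectic module $V_R/R$. The homomorphism $\SO(V)\to\Sp(V/k)$ is an isogeny. Hence the variety of Lagrangians is $\SO(V)/P$, where $P$ is the stabilizer of $L_{\leq1}\subset V$.

\subsection{The logarithmic derivative}
Let $U\coloneqq L^\times/\mathbb G_m$. This group is the open subset of $\PP(S)$ on which the constant term is nonzero. Let $A$ be the group scheme of algebra automorphisms of $L$ preserving $L_{\leq1}$. Its points are the substitutions
\[
x_i\mapsto t_i+\sum_ja_{ij}x_j,\qquad t_i^2=0,\quad(a_{ij})\in\GL_m.
\]
It preserves every $L_{\leq j}$, and it normalizes the span of the $\partial_i$. Thus $A\subset P$. Put
\[
U_0\coloneqq\{u\in U\mid\partial_i(u)/u\in L_{\leq1}\text{ for all }i\}.
\]

\begin{lemma}\label{P}
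We have $P=U_0\rtimes A$, where $U_0$ acts on $\PP(S)$ by multiplication. In particular, $P$ preserves $U$.
\end{lemma}

\begin{proof}
The group $P$ normalizes the algebra $L$ generated by $L_{\leq1}$. This gives a retraction $P\to A$. Since $L_R$ is its own centralizer in $\End(S_R)$, the kernel consists of the multiplications by those $u\in U$ which normalize $V$. The formula $u^{-1}\partial_iu=\partial_i+\partial_i(u)/u$ shows that the kernel is $U_0$.
\end{proof}

\begin{proposition}\label{log}
\begin{enumerate}
\item[{\rm (1)}] For $u\in U(R)$, there is a unique $f=\lambda(u)\in(L/L_{\leq2})_R$ such that
\begin{equation}\label{dlog}
\partial_i(u)/u\equiv\partial_i(f)\pmod{L_{\leq1}}\quad\text{for all }i.
\end{equation}
\item[{\rm (2)}] The map $\lambda\colon U\to L/L_{\leq2}$ is an $A$-equivariant homomorphism and a trivial $U_0$-torsor.
\item[{\rm (3)}] If $Y\subset L/L_{\leq2}$ is an $A$-stable locally closed subvariety, then $\lambda^{-1}(Y)$ is a $P$-stable variety, and $k(\lambda^{-1}(Y))^P=k(Y)^A$.
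\end{enumerate}
\end{proposition}

\begin{proof}
Normalize the constant term of $u$ to be $1$. By induction on the degree, there is a unique factorization $u=\prod_{I\neq\emptyset}(1+f_Ix^I)$ with $f_I\in R$. We have
\begin{equation}\label{factor}
\partial_i(1+tx^I)/(1+tx^I)=t\,\partial_i(x^I)\qquad(|I|\geq2),
\end{equation}
and $\partial_i(1+tx_i)/(1+tx_i)=t+t^2x_i$. Hence $f=\sum f_Ix^I$ satisfies \eqref{dlog}. An element whose derivatives all lie in $L_{\leq1}$ belongs to $L_{\leq2}$. This proves (1).

By \eqref{dlog}, the map $\lambda$ is a homomorphism with kernel $U_0$. It is equivariant because $A$ preserves $L_{\leq1}$ and normalizes the span of the $\partial_i$. In the coordinates $f_I$, it is the projection onto the coordinates with $|I|\geq3$. So it has a section, and $U_0$ is an affine space. This proves (2), and (3) follows from Lemma~\ref{P}.
\end{proof}

\subsection{Invariant fields of $A$}

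\begin{lemma}\label{wedge}
Let $1\leq j<m$. If $g\in\GL_m(\kb)$ and $\xi\in\mathfrak{gl}_m(\kb)$ are not scalars, then $g-1$ and $\xi$ have rank at least $\binom{m-2}{j-1}$ on $L_j$.
\end{lemma}

\begin{proof}
Choose a $g$-stable plane $\Pi\subset L_1$ on which $g$ is not scalar, and a $g$-stable complete flag in $L_1/\Pi$. Then $L_j$ has a stable filtration in which $\binom{m-2}{j-1}$ of the quotients are tensor products of $\Pi$ with a line. The operator $g-1$ is nonzero on each of these. The same argument applies to $\xi$.
\end{proof}

\begin{proposition}\label{Arational}
Let $6\leq a\leq m$ and $W\coloneqq L_{\leq a}/L_{\leq4}$. Let $Y$ be an $A$-equivariant affine bundle of rank at least $m^2+m$ over a nonempty $A$-stable open subset of $W$. Then $k(Y)^A$ is rational.
\end{proposition}

\begin{proof}
We first show that $A$ acts generically freely on $W$. Let $1\neq g\in A(\kb)=\GL_m(\kb)$ and $0\neq\xi\in\Lie(A)_{\kb}$. We claim that $g-1$ and $\xi$ have rank at least $\binom{m-2}{4}$ on $W$.

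If $g$ is not scalar, apply Lemma~\ref{wedge} to $L_5$. If $g$ is a scalar $c$, it acts on $L_5$ and $L_6$ by $c^5$ and $c^6$, which are not both $1$. If the linear part of $\xi$ is not scalar, use Lemma~\ref{wedge} again. If it is a nonzero scalar, then $\xi$ is invertible on $L_{\leq5}/L_{\leq4}$. If it is zero, we may assume $\xi=\partial_1$, and $\partial_1\colon L_6\to L_5$ has rank $\binom{m-1}{5}$. The claim follows.

We have $\binom{m-2}{4}>m^2+m=\dim\Lie(A)\geq\dim A$. Thus the points of $W$ fixed by some $g\neq1$, or killed by some $\xi\neq0$, lie in a proper closed subset. This proves generic freeness.

Next put $W'\coloneqq(L_{\leq1})^m$. On the open set of tuples $(y_i)$ with independent linear parts, the map $(y_i)\mapsto(y_i^2)\in\mathbb A^m$ is faithfully flat. Two such tuples over $R$ with the same squares differ by a unique element of $A(R)$. Hence this map is an $A$-torsor, and $k(W')^A$ is rational. Applying Lemma~\ref{noname} to both projections of $W\times W'$, we see that $k(W)^A$ becomes rational after adjoining $m^2+m$ variables. We conclude by applying Lemma~\ref{noname} to $Y$.
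\end{proof}

\section{Pencils and quadratic covariants}\label{Covariants}

\subsection{The Lagrangian of a pencil}
Let $\psi$ be an alternating form on $V_R$. Given a basis of $V_R$, let $\pf(\psi)\in V_R$ be the vector whose coordinates are the principal Pfaffians of size $2m$. It lies in the radical of $\psi$, and a change of basis multiplies it by a unit. For an indeterminate $c$, write
\[
\pf(\psi+cB)=r_0+r_1c+\dots+r_mc^m.
\]
The vector $r_m$ is a unit multiple of $1\in V$.

\begin{definition}
The form $\psi$ is \emph{regular} if $r_0,\dots,r_m$ span a direct summand of rank $m+1$. This summand is denoted by $X(\psi)$.
\end{definition}

Regularity is an open condition. Neither regularity nor $X(\psi)$ changes when $\psi$ is replaced by $a\psi+bB$ with $a\in R^\times$ and $b\in R$.

\begin{lemma}\label{pencil}
\begin{enumerate}
\item[{\rm (1)}] If $\psi$ is regular, then $X(\psi)$ is the unique Lagrangian of $V_R$ on which $\psi$ vanishes.
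\item[{\rm (2)}] Let $R=\kb$, and assume that $\psi$ vanishes on $L_{\leq1}$. Define a row vector $\nu\coloneqq(\psi(1,\partial_j))_j$ and a matrix $D\coloneqq(\psi(x_i,\partial_j))_{i,j}$. If $\nu,\nu D,\dots,\nu D^{m-1}$ are independent, then $\psi$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $r_i=0$ for $i<0$ and $i>m$. Then $\psi(r_i,\cdot)=B(r_{i-1},\cdot)$ for all $i$, so
\[
\psi(r_i,r_j)=B(r_{i-1},r_j)=\psi(r_{i-1},r_{j+1}).
\]
By iteration, both $\psi$ and $B$ vanish on $X(\psi)$. Conversely, let $X$ be a Lagrangian on which $\psi$ vanishes. Locally on $R$, extend a basis of $X$ to a basis of $V_R$. An alternating matrix of size $2m$ with a zero principal block of size $m+1$ has Pfaffian zero. Hence all $r_i$ lie in $X$, and $X=X(\psi)$.

(2) The vector $\pf(\psi+cB)$ lies in the span of $1,x_1,\dots,x_m$. Its coordinates are the maximal minors of the matrix obtained by placing $\nu$ above $D+c$. They are
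\[
\bigl(\det(D+c),\ \nu\operatorname{adj}(D+c)\bigr).
\]
The determinant is monic of degree $m$ in $c$. The coefficient of $c^{m-1-i}$ in $\operatorname{adj}(D+c)$ is a monic polynomial of degree $i$ in $D$. Thus the $r_i$ are independent.
\end{proof}

\subsection{Quadratic covariants of a spinor}
Let $C_r\subset\End(S)$ be the span of the products of at most $r$ elements of $V$. It is stable under $\SO(V)$ and under $*$. It has the basis $x^I\partial^J$ with $|I|+|J|\leq r$. Put
\[
T_r\coloneqq\{\gamma+\gamma^*\mid\gamma\in C_r\},\qquad T\coloneqq T_{m-1}.
\]

\begin{lemma}\label{tau}
For $s\in S_R$, the formula
\[
\tau_s(\gamma+\gamma^*)\coloneqq\langle s,\gamma s\rangle\qquad(\gamma\in C_{m-1})
\]
defines a linear functional $\tau_s$ on $T_R$. For $\delta\in T$, the quadratic form $s\mapsto\tau_s(\delta)$ has polar form $\langle s,\delta s'\rangle$. If $g\in\GL(S_R)$ normalizes $V_R$, then
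\[
\tau_{gs}(g\delta g^{-1})=(g^*g)\,\tau_s(\delta).
\]
\end{lemma}

\begin{proof}
The polar form of $\langle s,\gamma s\rangle$ is $\langle s,(\gamma+\gamma^*)s'\rangle$. For $\gamma\in C_{m-1}$, the element $\gamma(x^I)$ is a combination of monomials $x^J$, where $I$ and $J$ differ in fewer than $m$ indices. Hence $\langle x^I,\gamma x^I\rangle=0$ for every $I$. If moreover $\gamma=\gamma^*$, the quadratic form is therefore zero. So $\tau_s$ is well defined. The last formula follows from the definition.
\end{proof}

If $\delta\in(C_r)_R$ is self-adjoint and involves neither $x_l$ nor $\partial_l$, then
\begin{equation}\label{freeindex}
\delta=\gamma+\gamma^*\quad\text{with }\gamma=\delta x_l\partial_l,\qquad\text{so }\delta\in(T_{r+2})_R.
\end{equation}
In particular, $L_{\leq5}\subset T$.

The elements of the above basis of $C_2$ are self-adjoint, except that $(x_i\partial_i)^*=x_i\partial_i+1$. Hence the self-adjoint elements form a hyperplane $C_2^+\subset C_2$, of dimension $m(2m+1)$. By \eqref{freeindex}, we have $V\subset C_2^+\subset T_4$. Two functionals on $(C_2)_R$ which agree on $C_2^+$ differ by a multiple of $\delta\mapsto\delta+\delta^*\in R$. Consequently:
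\begin{equation}\label{modB}
\text{the form $(y,y')\mapsto\theta(yy')$ on $V_R$ is determined modulo $RB$ by $\theta|_{C_2^+}$.}
\end{equation}

Put $Q(s)\coloneqq\tau_s(1)$. This is a nondegenerate $G$-invariant quadratic form on $S$. We denote its zero locus by $\mathcal Q\subset\PP(S)$.

\begin{lemma}\label{top}
For $u\in L_R^\times$ and $a\in L_{\leq5}$, we have $\tau_u(a)=u^2\int a\lambda(u)$, where $u^2\in R^\times$.
\end{lemma}

\begin{proof}
Let $a=x^I$, choose $l\notin I$, and put $f=\lambda(u)$. By \eqref{freeindex} and \eqref{dlog},
\[
\tau_u(a)=\int x^Ix_l\,u\,\partial_l(u)=u^2\int x^Ix_l\,\partial_l(f)=u^2\int x^If.
\]
The error term in \eqref{dlog} does not contribute, because $|I|+2<m$.
\end{proof}

\subsection{Spinors with prescribed covariants}
In this subsection we work over $\kb$.

\begin{lemma}\label{rank}
A nonzero element of $C_r$ has rank at least $2^{m-r}$ on $S$.
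\end{lemma}

\begin{proof}
We prove this for all $m\geq0$ by induction, the case $m=0$ being trivial. Write the element as $\delta_0+x_m\delta_1+\partial_m\delta_2+x_m\partial_m\delta_3$, where the $\delta_i$ involve only the first $m-1$ indices. Here $\delta_0\in C_r$ and $\delta_1,\delta_2,\delta_3\in C_{r-1}$. Its block matrix is
\[
\begin{pmatrix}\delta_0&\delta_2\\ \delta_1&\delta_0+\delta_3\end{pmatrix}.
\]
If $\delta_1$ or $\delta_2$ is nonzero, apply the induction hypothesis to it. Otherwise, the rank is $\operatorname{rk}\delta_0+\operatorname{rk}(\delta_0+\delta_3)$. This is at least $\operatorname{rk}\delta_3$, and it equals $2\operatorname{rk}\delta_0$ if $\delta_3=0$.
\end{proof}

\begin{proposition}\label{prescribe}
Let $E\subset T\cap C_4$ be a subspace with $2\dim E+1<2^{m-4}$. Every linear functional on $E$ is of the form $\tau_u|_E$ for some $u\in L_{\kb}$ with constant term $1$.
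\end{proposition}

\begin{proof}
Put $d=\dim E$, and let $s_0$ denote the constant term of $s$. Consider
\[
\Phi\colon S\to E^\vee\times\mathbb A^1,\qquad s\mapsto(\tau_s|_E,s_0).
\]
If $d\Phi_s$ is not surjective, then $\delta s$ is a multiple of $x_1\cdots x_m$ for some $[\delta]\in\PP(E)$. By Lemma~\ref{rank}, the set of such $s$ has codimension at least
\[
(2^{m-4}-1)-(d-1)>d+1.
\]
The fiber $\Phi^{-1}(0)$ is nonempty and has codimension at most $d+1$. Hence $\Phi$ is smooth at some point of this fiber, and its image contains a neighborhood of $0$. The image is stable under $(\theta,b)\mapsto(t^2\theta,tb)$ for $t\neq0$. Therefore $\Phi$ is surjective.
\end{proof}

\section{Proof of the main theorem}\label{Proof}

\subsection{The invariant quadric}

\begin{theorem}\label{quadric}
We have $k(\mathcal Q)^G\simeq k(L_{\leq m-3}/L_{\leq2})^A$, and this field is rational.
\end{theorem}

\begin{proof}
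Let $[s]\in\mathcal Q$. Extend $\tau_s|_{C_2^+}$ to a functional $\theta$ on $C_2$, and put $\psi_s(y,y')\coloneqq\theta(yy')$. This form is alternating, since $\theta(y^2)=q(y)Q(s)=0$. By \eqref{modB} and Lemma~\ref{tau}, it is well defined and equivariant up to units and multiples of $B$. On the open set $\Omega\subset\mathcal Q$ where it is regular, we obtain an equivariant morphism
\[
\kappa\colon\Omega\to\SO(V)/P,\qquad[s]\mapsto X(\psi_s).
\]
By Lemma~\ref{pencil} (1), the fiber $\kappa^{-1}(1)$ is the subscheme of $\Omega$ on which $\psi_s|_{L_{\leq1}}=0$.

For $u\in U(R)$, the conditions $Q(u)=0$ and $\psi_u|_{L_{\leq1}}=0$ together say that $\tau_u(L_{\leq2})=0$. By Lemma~\ref{top}, this means that $\lambda(u)$ lies in $Y\coloneqq L_{\leq m-3}/L_{\leq2}$. Thus
\[
\kappa^{-1}(1)\cap U=\Omega\cap\lambda^{-1}(Y)
\]
as schemes. This scheme is nonempty. Indeed, choose $\nu$ and $D$ satisfying the condition in Lemma~\ref{pencil} (2). Take a functional $\theta$ on $C_2$ with
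\[
\theta(L_{\leq2})=0,\qquad\theta(\partial_j)=\nu_j,\qquad\theta(x_i\partial_j)=D_{ij},
\]
and apply Proposition~\ref{prescribe} with $E=C_2^+$.

Lemma~\ref{slice} and Proposition~\ref{log} (3) now give $k(\mathcal Q)^G\simeq k(Y)^A$. The projection $Y\to L_{\leq m-3}/L_{\leq4}$ is an equivariant affine bundle of rank $\binom m3+\binom m4\geq m^2+m$. So Proposition~\ref{Arational} applies.
\end{proof}

\subsection{The case where $m$ is odd}
In this subsection, $m\geq17$ is odd. Off the quadric, the form $\theta(yy')$ is not alternating, and we need a different construction.

Let $\theta\colon\End(S)_R\to R$ be a linear functional with $\theta(1)=1$. Put $V_\theta\coloneqq V_R\cap\Ker\theta$, so that $V_R=R\oplus V_\theta$. The elements
\[
\tx_i\coloneqq x_i+\theta(x_i),\qquad\td_i\coloneqq\partial_i+\theta(\partial_i)
\]
form a symplectic basis of $V_\theta$. The element $z_\theta\coloneqq\sum_i\tx_i\td_i$ satisfies $z_\theta y+yz_\theta=y$ for $y\in V_\theta$. This property determines it up to adding a scalar. Define $J\in\End(V_\theta)$ by $\theta(yy')=B(Jy,y')$.

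\begin{definition}
Let $\psi_\theta$ be the alternating form on $V_R$ given by
\[
\psi_\theta(1,y)\coloneqq\theta(yz_\theta),\qquad
\psi_\theta(y,y')\coloneqq B(Jy,Jy')\qquad(y,y'\in V_\theta).
\]
\end{definition}

Adding a scalar to $z_\theta$ does not change $\theta(yz_\theta)$. Hence $\theta\mapsto\psi_\theta$ is $\SO(V)$-equivariant. Expanding in the symplectic basis gives
\begin{equation}\label{expand}
\psi_\theta(y,y')=\sum_l\bigl(\theta(y\tx_l)\,\theta(y'\td_l)+\theta(y\td_l)\,\theta(y'\tx_l)\bigr)\qquad(y,y'\in V_\theta).
\end{equation}
Define matrices $M\coloneqq(\theta(\tx_i\tx_j))$ and $N\coloneqq(\theta(\tx_i\td_j))$. Then $M$ is symmetric, and
\begin{equation}\label{MN}
\bigl(\psi_\theta(\tx_i,\tx_j)\bigr)_{i,j}=MN^{\mathsf T}+NM.
\end{equation}

\begin{lemma}\label{depend}
Modulo $RB$, the form $\psi_\theta$ depends only on $\theta|_{T_5}$.
\end{lemma}

\begin{proof}
The restriction $\theta|_{T_5}$ determines $V_\theta$ and $z_\theta$. By \eqref{modB}, it determines $J$ up to adding a scalar $c$. Since $B(Jy,y')+B(Jy',y)=B(y,y')$, such a change adds $(c^2+c)B$ to $B(Jy,Jy')$.

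It remains to show that $yz_\theta\in(T_5)_R$ for $y=\tx_i$ and $y=\td_i$. The term $y\tx_i\td_i$ lies in $V_R$. Since $m-1$ is even, the other terms can be grouped into pairs $y(\tx_j\td_j+\tx_{j'}\td_{j'})$. Each pair is self-adjoint and involves only three indices. It lies in $(T_5)_R$ by \eqref{freeindex}.
\end{proof}

For $[s]\in\PP(S)\setminus\mathcal Q$, extend $\tau_s/Q(s)$ to a functional $\theta$ on $\End(S)$, and put $\psi_s\coloneqq\psi_\theta$. This form is well defined and equivariant modulo $B$. Since $B$ vanishes on $L_{\leq1}$, the restriction
\[
\rho(s)\coloneqq\psi_s|_{L_{\leq1}}
\]
defines a $P$-equivariant morphism from $\PP(S)\setminus\mathcal Q$ to the space $\mathcal F$ of alternating forms on $L_{\leq1}$. The group $U_0$ acts trivially on $\mathcal F$. By Proposition~\ref{log} and Lemma~\ref{top}, the restriction of $\rho$ to $U\setminus\mathcal Q$ descends to an $A$-equivariant morphism
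\[
\overline\rho\colon\bigl\{f\in L/L_{\leq2}\bigm|\textstyle\int f\neq0\bigr\}\to\mathcal F.
\]

\begin{lemma}\label{affine}
For $h\in(L_3\oplus L_4)_R$, we have
\[
\overline\rho(f+h)=\overline\rho(f)+\ell_f(h),
\]
where $\ell_f$ is a linear map depending only on $f$ modulo $L_{\leq4}$. Explicitly, let $\theta$ be attached to $u\in\lambda^{-1}(f)$, and put
\[
\eta_l\coloneqq\partial_l(h)+\theta(\partial_l(h)),\qquad\Delta\coloneqq\bigl(\theta(\tx_i\eta_j)\bigr)_{i,j}.
\]
Then
\begin{equation}\label{ell}
\ell_f(h)(1,\tx_i)=\theta\Bigl(\tx_i\sum_l\tx_l\eta_l\Bigr),\qquad
\bigl(\ell_f(h)(\tx_i,\tx_j)\bigr)_{i,j}=M\Delta^{\mathsf T}+\Delta M.
\end{equation}
\end{lemma}

\begin{proof}
Write $h=\sum h_Ix^I$, and put $w\coloneqq\prod(1+h_Ix^I)$. Then $\lambda(wu)=f+h$, $w^2=1$ and $w^*=w$. By \eqref{factor},
\[
wx_lw=x_l,\qquad w\partial_lw=\partial_l+\partial_l(h).
\]
Hence $wC_5w\subset(C_{15})_R\subset(C_{m-1})_R$. It follows that $\tau_{wu}(\delta)=\tau_u(w\delta w)$ for $\delta\in T_5$. By Lemma~\ref{depend}, we may compute $\rho(wu)$ with the functional $\theta'(\delta)\coloneqq\theta(w\delta w)$.

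The functionals $\theta$ and $\theta'$ agree on $L$, so they give the same $\tx_i$ and $M$. The elements $\td'_l$ attached to $\theta'$ satisfy $w\td'_lw=\td_l+\eta_l$. Thus $wz_{\theta'}w=z_\theta+\sum_l\tx_l\eta_l$, and $N$ is replaced by $N+\Delta$. Together with \eqref{MN}, this proves \eqref{ell}.

The expressions in \eqref{ell} are linear in $h$, and they involve only $\theta|_{L_{\leq5}}$. By Lemma~\ref{top}, this restriction depends only on $f$ modulo $L_{\leq m-6}$.
\end{proof}

\begin{lemma}\label{point}
There is $u\in U(\kb)$ such that $Q(u)\neq0$, $\rho(u)=0$, the form $\psi_u$ is regular, and $\ell_{\lambda(u)}$ is surjective.
\end{lemma}

\begin{proof}
Put $z\coloneqq\sum_ix_i\partial_i$ and
\[
E\coloneqq C_2^+\oplus V_0z\oplus L_3\oplus L_4\subset T\cap C_4.
\]
The inclusion $V_0z\subset T$ was shown in the proof of Lemma~\ref{depend}. The sum is direct, and $y\mapsto yz$ is injective on $V_0$, as one sees from the terms of length $3$ and $4$ in the basis $x^I\partial^J$. We have
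\[
\dim E=m(2m+1)+2m+\binom m3+\binom m4.
\]
For $m=17$ this is $3689$, and $2\cdot3689+1<2^{13}$. Each summand less than doubles when $m$ increases by one. So Proposition~\ref{prescribe} applies for all $m\geq17$. It is therefore enough to specify a suitable functional $\theta$ on $C_2+E$.

Set $\theta(1)=1$ and $\theta(V_0)=0$, so that $\tx_i=x_i$, $\td_i=\partial_i$ and $z_\theta=z$. Set $\theta(\partial_i\partial_j)=0$. Write $m=2r+1$, and prescribe
\[
M=\bigoplus_{a=1}^r\begin{pmatrix}0&1\\1&0\end{pmatrix}\oplus(0),\qquad
N=\bigoplus_{a=1}^r\begin{pmatrix}c_a&1\\0&c_a\end{pmatrix}\oplus(c_0),
\]
where $c_0,\dots,c_r\in\kb$ are chosen so that the $c_a^2+c_a$ are distinct. Set $\theta(x_iz)=0$. The matrix $NM$ is symmetric, so \eqref{MN} shows that $\psi_\theta$ vanishes on $L_{\leq1}$.

By \eqref{expand}, the matrix $D=(\psi_\theta(x_i,\partial_j))$ equals $N^2+N$. It has a single Jordan block for each eigenvalue $c_a^2+c_a$. Hence it has a cyclic row vector $\nu$. Set $\theta(\partial_jz)=\nu_j$. Then $\psi_\theta$ is regular by Lemma~\ref{pencil} (2).

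Finally, set $\theta(L_3)=0$, and let $\varphi\coloneqq\theta|_{L_4}$ be general. We show that the map \eqref{ell} is surjective.

Let $h\in L_4$. Then $\eta_l=\partial_l(h)$ and $\sum_lx_l\eta_l=4h=0$. So the first expression in \eqref{ell} vanishes, and $\Delta_{ij}=\varphi(x_i\partial_j(h))$. Since $\binom{m-2}{3}>m^2$, Lemma~\ref{wedge} shows that a general $\varphi$ is killed by no non-scalar element of $\mathfrak{gl}_m$. By duality, $\Delta$ runs through all matrices of trace zero. The identity matrix has trace $1$, and it is killed by $\Delta\mapsto M\Delta^{\mathsf T}+\Delta M$. We may therefore ignore the condition on the trace. Then $\Delta M$ can be any matrix with zero last column, in particular any strictly lower triangular matrix. Thus the second expression in \eqref{ell} runs through all alternating matrices.

Let $h\in L_3$. The first expression in \eqref{ell} is
\[
\varphi(x_ih)+\sum_lM_{il}\,\theta(\partial_l(h)),
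\]
and its second term does not depend on $\varphi$. For $0\neq y\in L_1$, we have $\dim yL_3=\binom{m-1}{3}>m$. Hence a general $\varphi$ vanishes on no such subspace, which means that $h\mapsto(\varphi(x_ih))_i$ is onto $\kb^{\,m}$. After multiplying $\varphi$ by a general scalar, the sum of the two terms is also onto. The two cases together give the surjectivity.
\end{proof}

\begin{theorem}\label{odd}
If $m\geq17$ is odd, then $k(\PP(S))^G$ is rational.
\end{theorem}

\begin{proof}
Let $W^\circ\subset L/L_{\leq4}$ be the $A$-stable open set on which $\int f\neq0$ and $\ell_f$ is surjective. It is nonempty by Lemma~\ref{point}. Let $Y$ be the zero scheme of $\overline\rho$ in the inverse image of $W^\circ$ in $L/L_{\leq2}$. By Lemma~\ref{affine}, the map $Y\to W^\circ$ is an equivariant torsor under the vector bundle $\Ker\ell$. Its rank is
\[
\binom m3+\binom m4-\binom{m+1}2\geq m^2+m.
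\]
Thus $Y$ is a variety, and $k(Y)^A$ is rational by Proposition~\ref{Arational}.

Let $\Omega\subset\PP(S)\setminus\mathcal Q$ be the open set where $\psi_s$ is regular. Define $\kappa\colon\Omega\to\SO(V)/P$ by $[s]\mapsto X(\psi_s)$. By Lemma~\ref{pencil} (1), the fiber $\kappa^{-1}(1)$ is the zero scheme of $\rho$ in $\Omega$. Hence $\Omega\cap\lambda^{-1}(Y)$ is a $P$-stable open subscheme of both $\kappa^{-1}(1)$ and $\lambda^{-1}(Y)$. It is nonempty by Lemma~\ref{point}. Lemma~\ref{slice} and Proposition~\ref{log} (3) give $k(\PP(S))^G\simeq k(Y)^A$.
\end{proof}

\subsection{Comparison of $\Spin_{2m+1}$ and $\Spin_{2m+2}$}
We use the notation of Subsection~\ref{even}. The following theorem contains Theorem~\ref{MT1}.

\begin{theorem}\label{main}
For every $m\geq16$, the fields
\[
k(S)^{\Spin_{2m+1}},\qquad k(S^+\oplus S^-)^{\Spin_{2m+2}},\qquad k(S^+\oplus V')^{\Spin_{2m+2}}
\]
are rational over $k$.
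\end{theorem}

\begin{proof}
Put $F\coloneqq k(\PP(S))^G$ and $K\coloneqq k(S^+)^{G'}$. The center $\mu_2$ of $G$ acts on $S$ by scalars, so homogeneous invariants have even degree. By Lemma~\ref{cone}, we have $k(S)^G=F(Q)$.

Assume first that $m$ is even. Lemma~\ref{tau}, applied to $L'$, gives a $G'$-equivariant linear map $v\mapsto Q_v$ from $V'$ to the space of quadratic forms on $S^+$, namely $Q_v(s)=\tau_s(v)$. The polar form $\langle s,es'\rangle$ of $Q_e$ is nondegenerate on $S^+$, because $m+1$ is odd. Since $S$ is absolutely irreducible, the polar forms of $Q_e$ and $Q$ are proportional. A $G$-invariant quadratic form with zero polar form is zero, as otherwise it would define an invariant hyperplane over $\kb$. Hence $Q_e$ is a nonzero multiple of $Q$.

Over the open set of those $s\in S^+$ for which $v\mapsto Q_v(s)$ is nonzero, consider
\[
I\coloneqq\{(s,[v])\mid Q_v(s)=0\}\subset S^+\times\PP(V').
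\]
This is the projective bundle of an equivariant vector bundle of rank $2m+1$. By Theorem~\ref{free}, the group $G'$ acts generically freely on $S^+$. We apply Lemma~\ref{noname} to the projections of $I$ and $S^+\times\PP(V')$ to $S^+$. We apply Lemma~\ref{slice} to their projections to the open orbit $G'/GZ\subset\PP(V')$. Writing $\widehat{\mathcal Q}\subset S$ for the cone over $\mathcal Q$, we obtain
\[
K(t_1,\dots,t_{2m})\simeq k(\widehat{\mathcal Q})^{GZ},\qquad
K(t_1,\dots,t_{2m+1})\simeq k(S)^{GZ}=F(Q^2).
\]
Since $Z$ acts by scalars, Lemma~\ref{cone} shows that $k(\widehat{\mathcal Q})^{GZ}$ is purely transcendental over $k(\mathcal Q)^G$. By Theorem~\ref{quadric}, the field $K(t_1,\dots,t_{2m})$ is therefore rational. Hence $F(Q^2)$ is rational, and so is the isomorphic field $F(Q)=k(S)^G$. By Lemma~\ref{noname}, the other two fields are obtained from $K$ by adjoining $2^m$ and $2m+2$ variables, respectively. They are rational as well.

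Assume now that $m$ is odd. Then $F$ is rational by Theorem~\ref{odd}, and so is $k(S)^G$. Lemma~\ref{slice} gives $k(\PP(S^+)\times\PP(V'))^{G'}\simeq F$. By Lemma~\ref{cone}, the fields $k(S^+\times\PP(V'))^{G'}$ and $k(S^+\oplus V')^{G'}$ are rational.

Let $H$ be the image of $G'$ in $\GL(S^+)$. By Theorem~\ref{free}, the action on $S^+$ defines an $H$-torsor over $K$. Let $Y_1$ and $Y_2$ be the twists of $\PP(V')$ and $\PP(S^-)$ by this torsor. They are Severi--Brauer varieties, and
\[
K(Y_1)=k(S^+\times\PP(V'))^{G'},\qquad K(Y_2)=k(S^+\times\PP(S^-))^{G'}.
\]
The kernel of $G'\to H$ acts on $V'$ and $S^-$ by the same character. Hence $\Hom(S^-,V')$ is a representation of $H$, and its twist is a vector space over the infinite field $K$. A general $K$-point of this twist is geometrically a surjective linear map. It defines a linear projection $Y_2\dashrightarrow Y_1$, whose generic fiber is an affine space. Thus $K(Y_2)$ is purely transcendental over the rational field $K(Y_1)$. By Lemma~\ref{cone}, the field $k(S^+\oplus S^-)^{G'}$ is rational.
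\end{proof}

\section{Versal torsors and larger representations}\label{Applications}

\begin{corollary}\label{versal}
Let $n\geq33$.
\begin{enumerate}
\item[{\rm (1)}] If $n$ is odd, there is a versal $\Spin_n$-torsor over $k(t_1,\dots,t_d)$, where $d=2^{(n-1)/2}-n(n-1)/2$ is the essential dimension of $\Spin_n$.
\item[{\rm (2)}] If a representation $W$ of $\Spin_n$ has the spin representation as a quotient, then $k(W)^{\Spin_n}$ is rational.
\end{enumerate}
\end{corollary}

\begin{proof}
The spin representation is generically free by Theorem~\ref{free}. For $4\mid n$, we use here that the kernel of the action on $S^+$ acts faithfully on $S^-$ by scalars.

(1) The generic fiber of the quotient map of a generically free representation is a versal torsor. For the spin representation, its base field has transcendence degree $d$, and it is rational by Theorem~\ref{main}. The essential dimension equals $d$ by \cite[Theorem~2.1]{To}.

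(2) The quotient map is an equivariant affine bundle. Apply Lemma~\ref{noname} and Theorem~\ref{main}.
\end{proof}

\end{document}
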